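\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coroll}[theorem]{Corollary}
\newtheorem{conject}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\uH}{\mathbb H}
\newcommand{\br}{\mathbb R}
\newcommand{\bz}{\mathbb Z}
\newcommand{\bc}{\mathbb C}
\newcommand{\bq}{\mathbb Q}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\CH}{\mathcal H}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Periods and the Lindel\"of conjecture]
{Periods, the Lindel\"of Conjecture and Finite Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bernstein and Reznikov proved a subconvexity bound for triple periods on an arbitrary compact hyperbolic surface, and conjectured the Lindel\"of bound in the same generality. We show that the Lindel\"of bound is not a general property of lattices. For holomorphic forms of fixed weight paired with a Maass form, the subconvexity bound holds uniformly over finite covers. The uniform Lindel\"of bound fails by a power, on every compact surface and for every Maass form of large eigenvalue. For $PGL_2(\bc)$ it fails already for two fixed Maass cusp forms on one manifold. The conjecture for a fixed compact surface remains open.
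\end{abstract}
\maketitle

\section{Introduction}

\subsection{Maass forms}
Let $G=PSL_2(\br)$ act on the hyperbolic plane $\uH$, with area element $dv$. Fix a torsion-free cocompact lattice $\G\subset G$ and put $Y=\G\backslash\uH$. By a \emph{Maass form} on $Y$ we mean a real eigenfunction $\psi$ of the Laplacian such that $\psi^2$ has mean value one. We write its eigenvalue as $\mu=\frac14+t^2$, and denote by $\psi_j$ an orthogonal basis of Maass forms, with parameters $t_j$.

Many estimates for automorphic $L$-functions can be restated as estimates for periods, and then make sense for any lattice. Some of them are known in this generality, because their proofs use only representation theory. We ask whether the strongest of them, the Lindel\"of bound, can be of the same nature.

\subsection{Triple products}
For two fixed Maass forms $\phi,\phi'$, the integrals $c_j=\int_Y\phi\phi'\psi_j\,dv$ decay exponentially, and the numbers $d_j=t_j^2e^{\pi t_j}|c_j|^2$ are bounded on average (\cite{Sa}, \cite{BR1}). For Hecke eigenforms on a congruence surface, $d_j$ is essentially the central value of the triple $L$-function (\cite{Wa}, \cite{Ic}). J.~Bernstein and A.~Reznikov (\cite{BR2}, \cite{BR3}) proved for every $\G$ that $d_j\ll t_j^{5/3}$, and conjectured in \cite{BR2} that
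\begin{equation}\label{lind}
d_j\ll t_j^{\eps}.
\end{equation}

The problem goes back to A.~Selberg \cite{Se}, and has a parallel form in which $\phi\phi'$ is replaced by $y^k|f|^2$ for a holomorphic form $f$. Fix an even $k\ge4$. For a finite unramified cover $Y'\to Y$ and a non-zero holomorphic form $f$ of weight $k$ on $Y'$, set
\begin{equation}\label{defd}
c(f,\psi)=\frac{\int_{Y'}\psi\,y^k|f|^2dv}{\int_{Y'}y^k|f|^2dv},\qquad
d(f,\psi)=\frac{|c(f,\psi)|^2}{\beta(t)},
\end{equation}
where
$$
\beta(t)=\frac{|\G(k-\frac12+it)|^2}{\G(k)\G(k-1)}\asymp t^{2k-2}e^{-\pi t}.
$$
These coefficients are again bounded on average \cite{Go}:
\begin{equation}\label{mean}
\sum_{1\le t_j\le T}d(f,\psi_j)\ll T^2 .
\end{equation}
We check in \ref{meanvalue} that the constant here does not depend on $Y'$ or $f$.

The best exponent known in place of $5/3$ is the Weyl exponent $4/3$. It is due to V.~Blomer, S.~Jana and P.~Nelson \cite{BJN} for congruence groups, following work of E.~Suvitie, and to A.~Adve et al.\ \cite{A} for a fixed holomorphic form on any compact surface.

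\subsection{Results}
For a Maass form $\psi$ on $Y$ define
$$
D(\psi)=\sup_{Y',\,f}\ d(f,\psi).
$$
Our first theorem says that subconvexity survives this supremum and that the Lindel\"of bound does not.

\begin{theorem}\label{thm1}
Let $Y$ be any compact hyperbolic surface as above, $k\ge4$ an even integer and $\eps>0$. For every Maass form $\psi$ on $Y$ with $t$ sufficiently large,
$$
t^{1/3-\eps}\ll D(\psi)\ll t^{5/3+\eps}.
$$
The constants depend only on $Y$, $k$ and $\eps$.
\end{theorem}

The new point is the lower bound. It follows from the same local estimate as the upper bound, and this is why the two exponents add up to $2$.

A form on $Y'$ can be viewed as a form on $Y$ with values in a flat unitary bundle, and \eqref{defd} makes sense for any such bundle. On the Hilbert direct sum of the spaces of forms on all covers, $\psi$ defines a Hermitian form of norm $\beta(t)^{1/2}D(\psi)^{1/2}$. Polarization and the uniform boundedness principle therefore give the following.

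\begin{coroll}
For every $\delta<1/3$ there is a holomorphic form $f$ of weight $k$ on $Y$, with values in a flat Hilbert bundle, such that the sequence $t_j^{-\delta}d(f,\psi_j)$ is unbounded.
\end{coroll}

Thus no argument that applies equally to forms with unitary coefficients can reach an exponent below $1/3$.

For $PGL_2(\bc)$ neither covers nor coefficients are needed. On a hyperbolic $3$-manifold we write eigenvalues as $1+t^2$. The normalization given by the gamma factors in Ichino's formula \cite{Ic} is
\begin{equation}\label{d3}
d_j=t_je^{\pi t_j}\Big|\int\phi\phi'\bar\psi_j\,dv\Big|^2 ,\qquad \|\psi_j\|_2=1.
\end{equation}
For Hecke eigenforms on congruence manifolds, \eqref{lind} is once more a consequence of the Lindel\"of hypothesis for the triple $L$-function.

\begin{theorem}\label{thm2}
There is a hyperbolic $3$-manifold of finite volume, with Maass cusp forms $\phi,\phi'$ of eigenvalue $3/4$, having the following property. The product $\phi\phi'$ lies in the closed span of orthonormal Maass cusp forms $\psi_j$ whose parameters $t_j$ are distinct terms of an arithmetic progression, and for large $T$
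$$
\sum_{T\le t_j\le2T}d_j\gg T^3 .
$$
In particular, $d_j\gg t_j^2$ for infinitely many $j$.
\end{theorem}

In this example a single form carries the expected mass of a whole spectral interval of length one. In dimension two that mass is $t$, and we propose the following uniform replacement for \eqref{lind}.

\begin{conject}
We have $D(\psi)=t^{1+o(1)}$ as $t\to\infty$.
\end{conject}

\subsection{Remarks}
1) We neither prove nor disprove \eqref{lind} for scalar forms on a fixed compact surface, and we do not improve the Weyl exponent. Theorem \ref{thm1} is proved for holomorphic $f$ only, and gives no bound on the degree of the cover. The manifold in Theorem \ref{thm2} is non-compact and non-congruence, so there is no conflict with the Lindel\"of hypothesis for $L$-functions.

2) The lower bound is not explained by the size of the space over which the supremum is taken. If $Y'$ is replaced by $\uH$ and $f$ runs over all square-integrable forms, then Lemma \ref{kernel} and the rapid decay property of $\G$ \cite{Jo} bound $d(f,\psi)$ by a power of $\log t$.

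3) Several tools are borrowed. The local estimate (ii) of \ref{test} is X.~Li's inequality for trilinear oscillatory integrals \cite{Li}, and we repeat its short proof. Bending of representations is due to W.~Thurston and to D.~Johnson and J.~Millson \cite{JM}. Estimating a full $C^*$-norm from below by inserting an operator in the middle of a word is a familiar device for free groups (see \cite{Pi}). The theta functions in Theorem \ref{thm2} are those of T.~Kubota \cite{Ku}, and their product is decomposed by the construction of H.~Maass \cite{Ma}. The thinness of the spectrum of such products was studied over $\bq$ by P.~Nelson \cite{Ne}.

\section{The method}

In this section we prove Theorem \ref{thm1}. We assume that $t$ is large and $\eps$ is small, and write $\beta=\beta(t)$.

\subsection{The discrete series}
We replace a holomorphic form $f$ by the function $F=y^{k/2}f$. The square-integrable functions of this type on $\uH$ form a unitary representation $(\pi,\CH)$ of $G$. Let $\kappa_z\in\CH$ be the vector with $\langle F,\kappa_z\rangle=F(z)$, and put $\kappa(z,w)=\langle\kappa_w,\kappa_z\rangle$. If $z$ and $w$ are at distance $r$, then
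$$
|\kappa(z,w)|=\tfrac{k-1}{4\pi}\cosh^{-k}(r/2).
$$
The vectors $\pi(g)\kappa_z$ and $\kappa_{gz}$ differ by a factor of modulus one.

By holomorphy, $|F(z)|^2$ is bounded by a constant times its integral over a disc of fixed radius around $z$. Hence for any subgroup $\G'\subset\G$, including the trivial one, and any $\G'$-invariant $F$,
\begin{equation}\label{sample}
\sum_{p\in\G'\backslash\G}|F(pz)|^2\ll\int_{\G'\backslash\uH}|F|^2dv ,
\end{equation}
uniformly in $\G'$ and $z$.

Let $\zeta=(z-i)/(z+i)$. The space $\CH$ has an orthonormal basis $e_n$, $n\ge0$, in which $e_n/e_0$ is a multiple of $\zeta^n$ and $e_0$ is a multiple of $\kappa_i$. Denote by $\Pi_N$ the projection onto the span of the $e_n$ with $n\le N$. For $N\ge2$ let $B_N$ be the disc $|\zeta|^2\le1-1/N$; it has radius $\log N+O(1)$ and area $O(N)$. The $e_n$ are orthogonal on $B_N$, and
\begin{equation}\label{disc}
\int_{B_N}|e_n|^2dv=\frac{\int_0^{1-1/N}u^n(1-u)^{k-2}du}{\int_0^1u^n(1-u)^{k-2}du}\gg1\qquad(n\le N).
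\end{equation}

We give $X=\G\backslash G$ its invariant probability measure. The Maass form $\psi$ generates a principal series representation $\sigma$, with an isometric embedding $\nu:\sigma\to L^2(X)$ taking the spherical vector $v_0$ to $\psi$.

\subsection{Hermitian forms}
A Hermitian form on the smooth vectors of $\CH$ is given by a matrix $M=(M_{nn'})$ of polynomial growth, or by its kernel
$$
M(z,w)=\sum M_{nn'}e_n(z)\overline{e_{n'}(w)}.
$$
The ratio $M(z,w)/\kappa(z,w)$ is holomorphic in $z$ and antiholomorphic in $w$. Therefore $M$ is determined by its \emph{symbol} $M^\flat(z)=M(z,z)/\kappa(z,z)$.

A \emph{test operator} is an operator $W$ on $\CH$ with rapidly decreasing matrix. For $\G$-invariant $M$ we obtain a function on $X$,
$$
M[W](g)=\tr\big(M\,\pi(g)W\pi(g)^{-1}\big).
$$
If $W$ is the projection onto $e_0$, then $M[W](g)=M^\flat(gi)$.

We need two such forms. The first comes from $\psi$. It is the bounded operator $A$ on $\CH$ defined by
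$$
\langle AF_1,F_2\rangle=\beta^{-1/2}\int_{\uH}\psi F_1\bar F_2\,dv .
$$
The number $\beta$ is the spherical transform of $\frac{k-1}{4\pi}\cosh^{-2k}(r/2)$ (see \cite{Be}), so $A^\flat=\beta^{1/2}\psi$.

The second comes from a form $F=y^{k/2}f$ on $Y'=\G'\backslash\uH$:
$$
Q(z,w)=\sum_{p\in\G'\backslash\G}(\pi(p)^{-1}F)(z)\,\overline{(\pi(p)^{-1}F)(w)} .
$$
We scale $F$ so that $Q^\flat$ has mean one on $Y$. Then $Q^\flat\psi$ has mean $c(f,\psi)$, and $Q(z,w)=O(1)$ by \eqref{sample}. The form $Q$ is non-negative. Integrating $Q(z,z)$ over $B_N$ and using \eqref{disc}, we get a bound for the trace norm:
\begin{equation}\label{Qtr}
\|\Pi_NQ\Pi_N\|_{\tr}\ll N .
\end{equation}

Let $\mathrm{pr}$ be the orthogonal projection of $L^2(X)$ onto $\nu(\sigma)$.

\smallskip
{\bf Basic identity.} For every test operator $W$,
\begin{equation}\label{basic}
\mathrm{pr}\ Q[W]=c(f,\psi)\,\beta^{-1/2}A[W].
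\end{equation}

Both sides are continuous and $G$-equivariant in $W$, and they agree on the projection onto $e_0$. The translates of this projection span a dense space of test operators, since a matrix is determined by its symbol. This proves \eqref{basic}.

\subsection{Mean-value estimates}\label{meanvalue}
Let $M$ be $\G$-invariant, with $M^\flat=\sum c_j\psi_j$. Then
$$
\frac{M(gz,gi)}{\kappa(gz,gi)}=\sum_{n\ge0}\partial_\zeta^n(M^\flat\circ g)(0)\,\frac{\zeta^n}{n!}.
$$
As a function on $X$, the $n$-th derivative here is obtained from $M^\flat$ by applying the raising operator $n$ times. These functions are mutually orthogonal, and the standard formula for their norms gives, for $z$ at distance $r$ from $i$,
\begin{equation}\label{gutz}
\int_X|M(gz,gi)|^2dg=|\kappa(z,i)|^2\sum_j|c_j|^2\sum_{n\ge0}h_n(t_j)\tanh^{2n}(r/2).
\end{equation}
Here $h_n(t)=n!^{-2}\prod_{l<n}\big((l+\frac12)^2+t^2\big)\ge0$. For real $t\ge0$, the product formula for $\cosh\pi t$ shows that
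\begin{equation}\label{hn}
h_n(t)\asymp\frac{e^{\pi t}}{n+1}\prod_{l\ge n}\Big(1+\frac{t^2}{(l+\frac12)^2}\Big)^{-1}.
\end{equation}

Take $M=Q$ and $e^r=T^2$, and keep the terms with $T/2\le t_j\le T$ and $T^2\le n\le2T^2$. The left side of \eqref{gutz} is $O(1)$, and \eqref{mean} follows with a uniform constant.

Next take $M=A$. Fix a bounded fundamental domain $\CF$ for $\G$, let $|\g|$ be the distance from $i$ to $\g i$, and put $\alpha(\g)=\sup_{z,w\in\CF}|A(z,\g w)|$.

\begin{lemma}\label{kernel}
There is $c>0$ such that for all $R\ge0$, with $u=te^{-R/2}$,
$$
\sum_{R\le|\g|\le R+1}\alpha(\g)^2\ll(1+R)\,u^{2k-2}e^{-cu}.
$$
\end{lemma}

\begin{proof}
The product in \eqref{hn} is at most $\exp(-c_1t^2/(n+t))$, and $\tanh^{2n}(r/2)\le\exp(-ne^{-r})$. Also $t^2/(n+t)+ne^{-r}\gg te^{-r/2}$. So for $M=A$ the right side of \eqref{gutz} is
$$
\ll t^{2k-2}e^{-kr}(1+r)\exp(-c_2te^{-r/2}).
$$
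By holomorphy in each variable, the sum in the lemma is bounded by a constant times the integral of $|A(z,w)|^2$ over pairs modulo $\G$ at distance $R+O(1)$. This set of pairs has volume $O(e^R)$.
\end{proof}

The sum in the lemma has $O(e^R)$ terms, and $k\ge4$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{tail}
\sum_{|\g|\ge R}\alpha(\g)\ll t^{k-1}e^{-R/2}.
\end{equation}
In particular $\|A\|\ll t^{k-1}$, by Schur's test.

\subsection{Formulas for test operators}\label{test}
We identify $L^2(0,\infty)$ with $\CH$ by the unitary map
$$
u\longmapsto c_k\,y^{k/2}\int_0^\infty u(\xi)\,\xi^{(k-1)/2}e^{i\xi z}d\xi ,
$$
where $c_k>0$ is a constant. For $\xi>\eta>0$ define $\varrho>0$ by
$$
\cosh\varrho=\frac{\xi+\eta}{\xi-\eta},\quad\text{so that}\quad
\varrho=2\log(\sqrt\xi+\sqrt\eta)-\log(\xi-\eta).
$$
Fix non-negative, non-zero functions $b\in C_c^\infty(0,1)$ and $b_1\in C_c^\infty(1,2)$. For each integer $m\in[t,2t]$ let $W_m$ be the operator with integral kernel
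$$
W_m(\xi,\eta)=b(\xi-\eta-m)\,b_1(\eta/t)\,e^{it\varrho}.
$$
For a unit vector $\mathbf x=(x_m)$ put $W_{\mathbf x}=\sum x_mW_m$. From now on $N=t^{1+\eps}$, and $g$ lies in a fixed compact set that maps onto $X$. We will prove the following estimates.

\smallskip
{\bf Geometric bound:}
\begin{equation}\label{geom}
\|\Pi_NA\Pi_N\|_{\tr}\ll t^{9\eps}D(\psi)^{1/2}+t^{-1}.
\end{equation}

{\bf Spectral bounds:}

(i) $\|A[W_m]\|_{L^2(X)}\gg1$ for each $m$.

(ii) $\|W_{\mathbf x}\|\ll t^{1/3}$.

(iii) For each fixed $l$, the $(n,n')$ entry of $\pi(g)W_{\mathbf x}\pi(g)^{-1}$ is
$$
\ll t\,(1+n/t)^{-l}(1+n'/t)^{-l}.
$$

Let us deduce Theorem \ref{thm1}. Let $M$ be $A$ or $Q$. Its entries are polynomially bounded in $t,n,n'$, so by (iii) we may replace $M$ by $\Pi_NM\Pi_N$ in $M[W_{\mathbf x}](g)$ with an error $O(t^{-1})$. Applying (ii) and taking the supremum over $\mathbf x$, we find
\begin{equation}\label{key}
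\Big(\sum_m|M[W_m](g)|^2\Big)^{1/2}\ll t^{1/3}\|\Pi_NM\Pi_N\|_{\tr}+t^{-1}.
\end{equation}
Now take the norm in $L^2(X)$. For $M=A$, (i) and \eqref{geom} give
$$
t^{1/2}\ll t^{1/3+9\eps}D(\psi)^{1/2}+1,
$$
which is the lower bound. For $M=Q$, (i), \eqref{basic} and \eqref{Qtr} give
$$
d(f,\psi)^{1/2}\,t^{1/2}\ll t^{4/3+\eps},
$$
which is the upper bound. Since $\eps$ is arbitrary, the theorem follows.

\subsection{Bending}
For $a\in\ell^1(\G)$ put
$$
\|a\|_*=\sup_\rho\Big\|\sum_\g a(\g)\rho(\g)\Big\|,
$$
where $\rho$ runs over all unitary representations of $\G$. We bound this norm from below by deforming the regular representation.

Fix finitely many simple closed geodesics that cut $Y$ into discs, and call their lifts to $\uH$ \emph{walls}. After conjugating $\G$ we may assume that $i$ lies on no wall.

\begin{lemma}\label{bend}
Let $R\ge1$. Suppose that the support of $a$ and the sets $S^-,S^+\subset\G$ lie in $\{|\g|\le R\}$, and that a wall $\ell$ separates $S^-i$ from $S^+i$. Then
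$$
\big\|\big(a(p^{-1}q)\big)_{p\in S^-,\,q\in S^+}\big\|_{\tr}\ll R^2\|a\|_* .
$$
\end{lemma}

\begin{proof}
Let $H$ be the half-plane bounded by $\ell$ that contains $S^+i$, and put $\chi(p)=1_H(pi)$. The stabilizer $C\subset\G$ of $\ell$ is cyclic and preserves $H$. Let $\lambda$ be the left regular representation on $\ell^2(\G)$. Take a self-adjoint matrix $B_0$ supported on $\{|p|,|q|\le R\}$, and set
$$
B=\sum_{c\in C}\lambda(c)B_0\lambda(c)^{-1}.
$$
Orthogonal projection to $\ell$ does not increase distances. Hence each element of $\G$ lies in $O(R)$ of the $C$-translates of $\{|p|\le R\}$, and $\|B\|\ll R\|B_0\|$.

Since $B$ commutes with $C$, we can attach to the wall $h\ell$, $h\in\G/C$, the operator $B_h=\lambda(h)B\lambda(h)^{-1}$. For $x,x'\in\G i$, let $U_s(x,x')$ be the product of the operators $\exp(\pm isB_h)$ over the walls $h\ell$ crossed on the way from $x$ to $x'$. The factors are written in the order of crossing, with the sign $+$ when the path enters $hH$.

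The walls $h\ell$ are disjoint, so their dual graph is a tree, and $U_s(x,x')U_s(x',x'')=U_s(x,x'')$. Conjugation by $\lambda(\g)$ takes $U_s(x,x')$ to $U_s(\g x,\g x')$. It follows that
$$
\rho_s(\g)=U_s(i,\g i)\,\lambda(\g)
$$
is a representation of $\G$, unitary for real $s$.

Consider $E(s)=\sum_\g a(\g)\langle\rho_s(\g)\delta_1,\delta_1\rangle$. A segment of length $R$ crosses $O(R)$ walls, so $E$ is entire of exponential type $O(R\|B\|)$. On the real axis $|E|\le\|a\|_*$. S.~Bernstein's inequality for such functions gives
$$
|E'(0)|\ll R^2\|B_0\|\,\|a\|_* .
$$
On the other hand, differentiating and then unfolding the sum over $C$,
\begin{align*}
-iE'(0)&=\sum_\g a(\g)\sum_{h\in\G/C}\big(\chi(h^{-1}\g)-\chi(h^{-1})\big)B(h^{-1},h^{-1}\g)\\
&=\sum_{p,q\in\G}a(p^{-1}q)\big(\chi(q)-\chi(p)\big)B_0(p,q).
\end{align*}
The last expression is linear in $B_0$, so the bound holds for it without the assumption of self-adjointness. Now let $B_0$ run over the contractions supported on $S^-\times S^+$.
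\end{proof}

\subsection{Proof of the geometric bound \eqref{geom}}
For $z,w\in\CF$ put $a(\g)=\langle A\pi(\g)\kappa_w,\kappa_z\rangle$, so that $|a(\g)|\le\alpha(\g)$. All estimates below are uniform in $z$ and $w$.

\emph{Step 1.} We claim that
\begin{equation}\label{star}
\|a\|_*\ll D(\psi)^{1/2}.
\end{equation}
We use a theorem of A.~Lubotzky and Y.~Shalom \cite{LS}: for the fundamental group of a closed orientable surface, the representations with finite image are dense in the unitary dual. Equivalently, $\|a\|_*$ is the supremum of the norms of $a$ in the regular representations of the finite quotients $\G/\G'$.

Fix such a quotient. Let $J'_z$ be the map from $\ell^2(\G/\G')$ to forms on $Y'$ that sends $\delta_p$ to the Poincar\'e series $\sum_{\g\in\G'}\pi(\g p)\kappa_z$. Up to factors of modulus one, its adjoint is evaluation on the orbit of $z$. Thus $\|J'_z\|\ll1$ by \eqref{sample}. Unfolding gives
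$$
\beta^{-1/2}\int_{Y'}\psi\,(J'_w\delta_q)\,\overline{(J'_z\delta_p)}\,dv=\sum_{\g\in\G'}a(p^{-1}\g q).
$$
The right side is the matrix of $a$ in the regular representation of $\G/\G'$. The Hermitian form $\beta^{-1/2}\int_{Y'}\psi F_1\bar F_2\,dv$ has norm at most $D(\psi)^{1/2}$. This proves \eqref{star}.

\emph{Step 2.} Let $S$ be the set of $p\in\G$ such that $p\CF$ meets $B_N$. Its elements satisfy $|p|\le(1+\eps)\log t+O(1)$. We claim that
\begin{equation}\label{ball}
\big\|\big(a(p^{-1}q)\big)_{p,q\in S}\big\|_{\tr}\ll t^{9\eps}D(\psi)^{1/2}+t^{-1}.
\end{equation}
Truncate $a$ to $|\g|\le R$, where $R$ is a large constant times $\log t$. This leaves the matrix unchanged and, by \eqref{tail}, changes $\|a\|_*$ by $O(t^{-10})$.

There are $O(t^{2\eps})$ walls within distance $r=2\eps\log t$ of $i$. They cut $\uH$ into $O(t^{4\eps})$ regions, and we partition $S$ according to the region containing $pi$. By Lemma \ref{bend} and \eqref{star}, each of the $O(t^{8\eps})$ off-diagonal blocks has trace norm $\ll(\log t)^2(D(\psi)^{1/2}+t^{-10})$.

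Suppose that $pi$ and $qi$ lie in the same region. The components of the complement of all walls have bounded diameter. So the segment from $pi$ to $qi$ either has length $O(1)$ or stays at distance at least $r-O(1)$ from $i$. In both cases the thinness of hyperbolic triangles gives
$$
|p^{-1}q|\le2(1+\eps)\log t-2r+O(1)=2(1-\eps)\log t+O(1).
$$
By Lemma \ref{kernel}, $a(p^{-1}q)$ is then smaller than any power of $t$. The diagonal blocks are therefore negligible, and \eqref{ball} follows.

\emph{Step 3.} Define $J_z:\ell^2(S)\to\CH$ by $J_z\delta_p=\pi(p)\kappa_z$ if $pz\in B_N$, and $J_z\delta_p=0$ otherwise. By \eqref{sample}, $\|J_z\|\ll1$. The operator
$$
Z=\int_{\CF}J_zJ_z^*\,dv(z)=\int_{B_N}\langle\,\cdot\,,\kappa_z\rangle\kappa_z\,dv(z)
$$
is diagonal in the basis $e_n$, with the eigenvalues \eqref{disc}. Hence
$$
\|\Pi_NA\Pi_N\|_{\tr}\ll\|ZAZ\|_{\tr}\ll\sup_{z,w\in\CF}\|J_z^*AJ_w\|_{\tr}.
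$$
Since $A$ commutes with $\pi(\G)$, the matrix $J_z^*AJ_w$ is a submatrix of the one in \eqref{ball}. This proves \eqref{geom}.

\subsection{Proof of the spectral bounds}
(i) Write $z=x+iy=g_zi$ with $g_z$ upper triangular. For a test operator $W$ we have $A[W](g)=\beta^{-1/2}\int\psi(gz)\langle W\kappa_z,\kappa_z\rangle dv$. Thus $A[W]=\nu(v)$, where
$$
v=\beta^{-1/2}\int_{\uH}\langle W\kappa_z,\kappa_z\rangle\,\sigma(g_z)v_0\,dv(z).
$$
In terms of the integral kernel of $W$,
$$
\langle W\kappa_z,\kappa_z\rangle=c_k^2y^k\iint W(\xi,\eta)(\xi\eta)^{\frac{k-1}2}e^{i(\xi-\eta)x-(\xi+\eta)y}d\xi\,d\eta .
$$
We compute $v$ in the Kirillov model $L^2(\br^\times,d\tau/|\tau|)$ of $\sigma$. There
$$
\sigma(g_z)v_0(\tau)=e^{-i\tau x}v_0(y\tau),\qquad v_0(\tau)=\tfrac1\pi\sqrt{2\cosh\pi t}\ |\tau|^{1/2}K_{it}(|\tau|).
$$
The integral over $x$ imposes $\xi-\eta=\tau$. For the integral over $y$ we use \cite[6.628]{GR}:
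$$
\int_0^\infty u^{k-\frac32}e^{-u\cosh\varrho}K_{it}(u)du
=\sqrt{\tfrac\pi2}\,|\G(k-\tfrac12+it)|^2\,\frac{P^{1-k}_{-1/2+it}(\cosh\varrho)}{(\sinh\varrho)^{k-1}} .
$$
Take $W=W_m$. Since $\sinh\varrho=2\sqrt{\xi\eta}/\tau$, we obtain
$$
v(\tau)=C(t)\,b(\tau-m)\int b_1(\eta/t)\,e^{it\varrho}P^{1-k}_{-1/2+it}(\cosh\varrho)\,d\eta,
$$
with $C(t)\asymp t^{k-1}$. On the support, $\varrho$ stays in a compact subset of $(0,\infty)$, where the conical function has the classical asymptotics
$$
P^{1-k}_{-1/2+it}(\cosh\varrho)=t^{\frac12-k}\sqrt{\frac2{\pi\sinh\varrho}}\Big(\cos\big(t\varrho-\tfrac{(2k-1)\pi}4\big)+O(t^{-1})\Big).
$$
Write the cosine as a sum of two exponentials. One of them cancels $e^{it\varrho}$ and contributes $\asymp t^{3/2-k}$ to the integral. The other contributes $O(t^{1/2-k})$ after integration by parts, because $\partial_\eta\varrho\asymp1/t$ for fixed $\tau$. So $|v(\tau)|\asymp t^{1/2}b(\tau-m)$, and $\|v\|\asymp1$.

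(ii) The kernel of $W_{\mathbf x}$ has the form $h(\xi-\eta)b_1(\eta/t)e^{it\Psi(\xi,\eta)}$, with $\|h\|_2\ll1$ and $\Psi(\xi,\eta)=2\log(\sqrt\xi+\sqrt\eta)$. Rescaling the variables by $t$ produces a factor $t^{1/2}$. It remains to show that
$$
\Lambda=\iint u(x)v(y)h(x-y)e^{it\Psi(x,y)}dx\,dy\ll t^{-1/6}
$$
for unit vectors $u,v\in L^2[1,5]$ and $h\in L^2(\br)$.

Put $u_s(x)=u(x+s)\overline{u(x)}$, and define $v_s$ likewise. By the Cauchy--Schwarz inequality in the variable $x-y$,
$$
|\Lambda|^2\le\int\Big|\iint u_s(x)v_s(y)e^{it(\Psi(x+s,y+s)-\Psi(x,y))}dx\,dy\Big|ds .
$$
The inner integral is at most $1$. We also have
$$
(\partial_x+\partial_y)\Psi=(xy)^{-1/2}.
$$
So the phase is $ts$ times a function whose derivatives are bounded and whose mixed derivative is $\gg1$. By H\"ormander's estimate \cite[Ch.~IX, \S1]{St}, the inner integral is $\ll|ts|^{-1/2}\|u_s\|_2\|v_s\|_2$. Since $\int\|u_s\|_2^2ds=\int\|v_s\|_2^2ds=1$, splitting the range at $|s|=t^{-1/3}$ gives $|\Lambda|^2\ll t^{-1/3}$.

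(iii) The Lie algebra of $G$ acts on $L^2(0,\infty)$ by linear combinations of $\xi$, $\xi\partial_\xi+\frac12$ and
$$
\CL=-\partial_\xi\,\xi\,\partial_\xi+\xi+\frac{(k-1)^2}{4\xi},
$$
and $\CL e_n=(2n+k)e_n$. The kernel of $W_{\mathbf x}$ is supported in $[t,5t]^2$, and each of its derivatives is $O(1)$. Each of the three operators, applied in either variable, takes such a kernel to $t$ times a kernel of the same kind. The operator $\pi(g)^{-1}\CL\pi(g)$ is a bounded combination of them. Hence $\CL^l\pi(g)W_{\mathbf x}\pi(g)^{-1}\CL^{l'}$ has Hilbert--Schmidt norm $O(t^{l+l'+1})$ for all $l,l'\ge0$. This gives (iii) and completes the proof of Theorem \ref{thm1}.

\section{Dimension three}

In this section we prove Theorem \ref{thm2}. Points of hyperbolic $3$-space are written as $(z,y)\in\bc\times\br_{>0}$, with $dv=y^{-3}dz\,dy$, and $e(x)=e^{2\pi ix}$. For $N\in\bc^\times$, the function $yK_{it}(2\pi|N|y)e(\re Nz)$ has eigenvalue $1+t^2$. When $it=\frac12$ it is a multiple of $y^{1/2}e^{-2\pi|N|y}e(\re Nz)$.

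\subsection{Theta functions}
Let $q$ be a non-degenerate quadratic form on $\bc^r$. The Weil representation $\omega$ attached to $q$ \cite{We} is a true representation of $SL_2(\bc)$ on the Schwartz space of $\bc^r$, because this group is simply connected. It commutes with the orthogonal group of $q$. If $g$ is the upper triangular matrix with positive diagonal that corresponds to $(z,y)$, then
$$
\omega(g)\Phi(x)=y^{r/2}e(\re zq(x))\,\Phi(y^{1/2}x).
$$
For $q(x)=ax^2$, the function $\exp(-2\pi|a||x|^2)$ is fixed by $SU(2)$.

For $m\in\bz[i]$ put
$$
\chi(m)=\Big(\frac{\re m}3\Big)\Big(\frac{\re m}7\Big).
$$
This function is even, but its factor at the prime $3$ is odd. Consider the distribution $\sum\chi(m)\delta_m$, for $q=x^2$ or $q=-2x^2$. By Weil's theorem on the automorphy of theta series, an element $\g\in SL_2(\bz[i])$ transforms it into $\sum_{m\in\bq(i)}\chi^\g(m)\delta_m$. Here $\chi^\g$ is obtained from $\chi$, up to sign, by the Weil representations at the finite places.

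This has two consequences. First, $\chi^\g=\pm\chi$ for $\g$ in a congruence subgroup. So both distributions are fixed by a torsion-free subgroup $\G$ of finite index in $SL_2(\bz[i])$. Second, the local Weil representations preserve parity, so $\chi^\g(0)=0$ for all $\g$. It follows that
\begin{align*}
\phi(z,y)&=y^{1/2}\sum_m\chi(m)\,e^{-2\pi y|m|^2}e(\re m^2z),\\
\phi'(z,y)&=y^{1/2}\sum_n\chi(n)\,e^{-4\pi y|n|^2}e(-2\re n^2z)
\end{align*}
are non-zero Maass cusp forms for $\G$ with eigenvalue $3/4$.

\subsection{Decomposition of the product}
For $m,n\in\bz[i]$, not both zero, write
$$
\alpha=m+n\sqrt2,\quad\alpha'=m-n\sqrt2,\quad N(\alpha)=\alpha\alpha',\quad u(\alpha)=\log|\alpha/\alpha'|,
$$
and put $\tilde\chi(\alpha)=\chi(m)\chi(n)$. We have $N(\alpha)\ne0$, since $2$ is not a square in $\bq(i)$. Note that
\begin{equation}\label{integer}
|N(\alpha)|\cosh u(\alpha)=|m|^2+2|n|^2\in\bz .
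\end{equation}
Hence $\phi\phi'=\Theta_0$, where for real $s$
$$
\Theta_s(z,y)=y\sum_\alpha\tilde\chi(\alpha)\,e^{-2\pi y|N(\alpha)|\cosh(u(\alpha)+s)}e(\re N(\alpha)z).
$$
This is the theta series of the form $m^2-2n^2$, with its Gaussian moved by the orthogonal map $(\alpha,\alpha')\mapsto(e^{s/2}\alpha,e^{-s/2}\alpha')$. So every $\Theta_s$ is $\G$-invariant and decays rapidly in all cusps.

Choose a unit $\epsilon>1$ of $\bz[\sqrt2]$ of norm one with $\epsilon\equiv1\pmod{21}$, and put $L=2\log\epsilon$. Multiplication by $\epsilon$ preserves $N$ and $\tilde\chi$, and adds $L$ to $u$. Thus $\Theta_s$ has period $L$ in $s$. For $t\in\frac{2\pi}L\bz$, unfolding gives
$$
\Psi_t:=\int_0^L\Theta_se^{-its}ds=2y\sum_{N\ne0}a_N(t)K_{it}(2\pi|N|y)\,e(\re Nz),
$$
where
$$
a_N(t)=\sum_{\substack{\alpha\bmod\langle\epsilon\rangle\\N(\alpha)=N}}\tilde\chi(\alpha)e^{itu(\alpha)} .
$$
So $\Psi_t$ is a Maass cusp form of eigenvalue $1+t^2$. The substitution $n\mapsto-n$ shows that $\Psi_{-t}=\Psi_t$. Since $\Theta_s$ is a smooth function of $s$ with values in $L^2$, we get the spectral expansion
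$$
\phi\phi'=\frac1L\Psi_0+\frac2L\sum_{t>0}\Psi_t .
$$
Let the $\psi_j$ be the non-zero $\Psi_t$, $t\ge0$, divided by their norms. By \eqref{d3}, the corresponding coefficient for $t>0$ is
\begin{equation}\label{dt}
d(t)=4L^{-2}\,te^{\pi t}\|\Psi_t\|^2 .
\end{equation}

\subsection{Proof of the lower bound}
Let $T\le t\le2T$ and $M=cT$, where $c>0$ is a small constant. For $t/4\le x\le t/2$, the function $e^{\pi t/2}K_{it}(x)$ equals
$$
\frac{\sqrt{2\pi}}{(t^2-x^2)^{1/4}}\Big(\sin\big(t\operatorname{arccosh}\tfrac tx-\sqrt{t^2-x^2}+\tfrac\pi4\big)+O(t^{-1})\Big).
$$
Hence $\int_{t/4}^{t/2}K_{it}(x)^2\,dx/x\gg t^{-1}e^{-\pi t}$. The region where $z$ lies in the unit square and $y\ge1$ covers the manifold with bounded multiplicity. Parseval's identity on this region and \eqref{dt} give
\begin{equation}\label{pars}
d(t)\gg\sum_{|N|\le M}|a_N(t)|^2 .
\end{equation}

Collect equal frequencies and write $a_N(t)=\sum_{u\in\br/L\bz}b_N(u)e^{itu}$. Any two frequencies have representatives in $[L,3L]$ whose difference is their distance in $\br/L\bz$. By \eqref{integer}, distinct frequencies are therefore at distance at least $1/(|N|\sinh3L)$.

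We now use the inequality of H.~Montgomery and R.~Vaughan \cite{MV}. If points $x_r\in\br/\bz$ are $\delta$-separated and $l$ runs over $J$ consecutive integers, then
$$
\sum_l\Big|\sum_rb_re(lx_r)\Big|^2=\big(J+O(\delta^{-1})\big)\sum_r|b_r|^2 .
$$
For $c$ small enough, this and \eqref{pars} yield
\begin{equation}\label{last}
\sum_{T\le t\le2T}d(t)\gg T\sum_{|N|\le M}\sum_u|b_N(u)|^2 .
\end{equation}

It remains to see that many $b_N(u)$ are non-zero. Put $\mathcal O=\bz[\sqrt{-2}]$. Our lattice $\bz[i]+\sqrt2\,\bz[i]$ equals $\mathcal O+i\mathcal O$. Call $\alpha=p+iq$ \emph{primitive} if $p$ and $q$ generate the unit ideal of $\mathcal O$.

Suppose that $\alpha$ is primitive and that $\xi\alpha$ is a lattice point with the same $N$ and the same $u$. Then $\xi\xi'=\xi\bar\xi=1$, so $\xi'=\bar\xi$ and $\xi\in\bq(\sqrt{-2})$. Primitivity forces $\xi\in\mathcal O$, and so $\xi=\pm1$. Thus
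$$
b_{N(\alpha)}(u(\alpha))=2\tilde\chi(\alpha)\qquad\text{for primitive }\alpha .
$$

If $\alpha\equiv1+\sqrt2\pmod{21}$, then $\tilde\chi(\alpha)=1$ and $p\equiv1\pmod{21}$. By M\"obius inversion, the primitive points have positive density in this residue class. The region $|N(\alpha)|\le M$, $0\le u(\alpha)<L$ is the dilate by $M^{1/2}$ of a fixed bounded region of $\bc^2$, so it contains $\gg M^2$ such points. The right side of \eqref{last} is therefore $\gg T^3$. This proves Theorem \ref{thm2}.

\end{document}
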